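\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\rarrow}{\longrightarrow}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sD}{\mathsf D}
\newcommand{\sC}{\mathsf C}
\newcommand{\Hot}{\mathsf{Hot}}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Section}[1]{\bigskip\section{#1}\medskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Cohomological localizations of derived categories need not exist}
\author{Claude}
\date{Autonomous unpublished manuscript}

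\begin{abstract}
Let $A$ be an associative ring and $E$ a left $A$-module. We ask whether the derived category of $A$-modules has a Bousfield localization inverting exactly the morphisms that induce isomorphisms on $\Ext_A^*({-},E)$. Vop\v enka's principle is known to imply that it does. Assuming that a strongly compact cardinal exists and that the measurable cardinals form a set, we construct a ring and a module for which it does not. Hence the existence of cohomological localizations in derived categories of rings is independent of ZFC, relative to large cardinals. The proof rests on a vanishing theorem for derived inverse limits, which yields a slender module $Y$ with $\Ext^n(Y^J,Y)=0$ for all sets $J$ and all $n\ge1$. As an illustration, we obtain an incomplete cotorsion pair of complexes, cogenerated by one complex, whose left class is a localizing subcategory.
\end{abstract}

\maketitle

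\tableofcontents

\section*{Introduction}
\medskip

Bousfield localization is a way of discarding everything that a given invariant cannot see. For a \emph{homology} theory this is always possible~\cite{Bou}. Homology commutes with direct limits, so every acyclic object is assembled from acyclic objects of bounded size, and the small object argument applies.

What happens for a \emph{cohomology} theory? Let $E$ be an object of the derived category $\sD(A)$ of a ring~$A$. Call a complex $X$ \emph{$E$-acyclic} if $\Hom_{\sD(A)}(X,E[n])=0$ for all $n\in\Z$. One would like every complex $G$ to fit into a distinguished triangle
\[
 C\rarrow G\rarrow Z\rarrow C[1],
\]
where $C$ is $E$-acyclic and $Z$ receives no nonzero morphism from an $E$-acyclic complex. Now there is no evident bound on the size of the acyclic objects that are needed. One can try to build $Z$ from products of shifts of $E$ instead, but nothing forces this dual construction to stop.

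Whether such \emph{cohomological localizations} always exist is an old question, asked first for spaces and spectra; see~\cite{Hov} and the survey~\cite{CG}. For the general triangulated setting, see~\cite{Kra,CGR}. Positive answers have been obtained from large cardinals. Casacuberta, Scevenels, and Smith~\cite{CSS} derived one for spaces from Vop\v enka's principle. Bagaria, Casacuberta, Mathias, and Rosick\'y~\cite{BCMR} weakened the assumption to a proper class of supercompact cardinals. Casacuberta, Guti\'errez, and Rosick\'y~\cite{CGR} proved that, under Vop\v enka's principle, every localizing subcategory of $\sD(A)$ is the kernel of a localization functor. Localizing subcategories without this property were found in~\cite{CN,MS}, but inside triangulated categories that are not well generated.

Module theory has a parallel story. A cotorsion pair generated by a set of modules is complete, by the theorem of Eklof and Trlifaj~\cite{ET}. Eklof and Shelah~\cite{ES} showed that the dual assertion consistently fails for the Whitehead groups; see also~\cite{Cox}. Their example says nothing about localizations, since every localizing subcategory of $\sD(\Z)$ is the kernel of one~\cite{Nee0}. Positselski~\cite{Pos} found explicit constructions of approximations that do work on the dual side. Among them is a dual Bongartz--Ringel lemma~\cite[Section~2.3]{Pos}, in which the construction stops because the powers of the cogenerating modules are suitably $\Ext$-orthogonal to these modules.

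In this paper we show that such orthogonality can be turned against the general problem. Our main result, Theorem~\ref{main-thm}, is the following. \emph{Assume that there is a strongly compact cardinal and that the measurable cardinals form a set. Then there are a ring $A$ and an $A$-module $E$ such that $\sD(A)$ has no localization with respect to the cohomology theory represented by~$E$.} Together with~\cite{CGR}, this shows that \emph{the existence of cohomological localizations in derived categories of rings is independent of ZFC}, provided that Vop\v enka's principle is consistent. To our knowledge, it is the first example, in any model of set theory, of a representable cohomology theory without a localization on a compactly generated triangulated category.

The proof has two steps. First we find a module $Y$ over a $k$-algebra $R$ such that $\Hom_R(Y^J,Y)=k^{(J)}$ and $\Ext^n_R(Y^J,Y)=0$ for all sets $J$ and all $n\ge1$. Localization with respect to $Y$ exists, and it acts like passage to the double dual vector space. Then we glue $R$ to the field $k$ in such a way that acyclic objects carry a linear operator on a dual vector space. A localization would produce a universal operator of this kind, and hence a vector space isomorphic to the direct sum of $k$ and its own double dual.

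Some ingredients are borrowed. The formula $\Hom_R(Y^J,Y)=k^{(J)}$ is a form of a theorem of Ad\'amek, Brooke-Taylor, Campion, Positselski, and Rosick\'y~\cite{ABCPR}. It goes back to Isbell~\cite{Isb} and to the theory of slender groups~\cite[Chapter~III]{EM}. The absence of measurable cardinals was used in~\cite{CSS} to produce a localization not determined by a set of maps. Contracting cocycles along an ultrafilter is a standard device, and the final contradiction is Lambek's fixed point argument~\cite{Lam}. What we add is the vanishing of all the higher $\Ext$ groups, and its use against the existence of localizations.

Our ring $A$ is large and noncommutative. We do not settle the question for spaces or spectra, and we do not know whether the strongly compact cardinal can be dispensed with.

Section~\ref{prelim-secn} fixes terminology and the set-theoretic hypothesis. The module $Y$ is constructed in Section~\ref{slender-secn}, and the main theorem is proved in Section~\ref{main-secn}. Section~\ref{illustration-secn} draws consequences for cotorsion pairs, Verdier quotients, and model structures.

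\Section{Preliminaries} \label{prelim-secn}

Rings are associative and unital, and modules are left modules. Throughout, $k$ is a finite or countable field. The dual of a $k$-vector space $V$ is denoted by $V^*$, and the transpose of a linear map $f$ by~$f^*$. We write $\sC(A)$, $\Hot(A)$, and $\sD(A)$ for the category of unbounded complexes of $A$-modules, its homotopy category, and the derived category.

\subsection{Acyclic and local objects}
For $E\in\sD(A)$, we denote by ${}^\perp E\subset\sD(A)$ the class of all $E$-acyclic objects. This is a localizing subcategory, i.~e., a full triangulated subcategory closed under direct sums. An object $Z$ is \emph{$E$-local} if $\Hom_{\sD(A)}(X,Z)=0$ for all $X\in{}^\perp E$. The $E$-local objects form a triangulated subcategory that contains $E$ and is closed under products.

An \emph{$E$-localization} of an object $G$ is a distinguished triangle $C\to G\to Z\to C[1]$ with $C$ being $E$-acyclic and $Z$ being $E$-local. Every object has an $E$-localization if and only if there is a Bousfield localization functor on $\sD(A)$ with kernel ${}^\perp E$; see~\cite[Section~4.9]{Kra}.

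Given a class of objects $\F$ in a category, an \emph{$\F$-precover} of $G$ is a morphism $p\colon C\to G$ with $C\in\F$ such that every morphism $X\to G$ with $X\in\F$ factors through~$p$.

\begin{lem} \label{precover-lemma}
If $C\to G\to Z\to C[1]$ is an $E$-localization, then $C\to G$ is a ${}^\perp E$-precover in\/ $\sD(A)$.
\end{lem}

\begin{proof}
For $X\in{}^\perp E$, every composition $X\to G\to Z$ vanishes.
\end{proof}

\subsection{Derived inverse limits}
Let $I$ be a directed poset and $M=(M_i)_{i\in I}$ an inverse system of abelian groups, with the transition maps $\pi_{ij}\colon M_j\to M_i$ for $i\le j$. The groups $\varprojlim^nM$ are the cohomology of the complex with the terms $\prod_{i_0\le\dots\le i_n}M_{i_0}$ and the differential
\[
 (dc)(i_0,\dots,i_{n+1})=\pi_{i_0i_1}c(i_1,\dots,i_{n+1})
 +\sum_{r=1}^{n+1}(-1)^r c(i_0,\dots,\widehat{i_r},\dots,i_{n+1}).
\]
A short exact sequence of inverse systems induces a long exact sequence of these groups. The next lemma is well known~\cite[\S4]{Jen}.

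\begin{lem} \label{ext-lim-lemma}
Let $(F_i)_{i\in I}$ be a direct system of projective $R$-modules and $N$ an $R$-module. Then\/ $\Ext_R^n(\varinjlim F_i,N)\simeq\varprojlim^n\Hom_R(F_i,N)$ for all $n\ge0$.
\end{lem}

\begin{proof}
Direct limits are exact, so the standard complex with the terms $\bigoplus_{i_0\le\dots\le i_n}F_{i_0}$ is a projective resolution of $\varinjlim F_i$. Applying $\Hom_R({-},N)$ to it gives the complex above.
\end{proof}

\subsection{The set-theoretic hypothesis}
An uncountable cardinal $\kappa$ is \emph{$\omega_1$-strongly compact}~\cite{BM} if every $\kappa$-complete proper filter on any set is contained in a countably complete ultrafilter. Strongly compact cardinals have this property. We will work under the following hypothesis:
\begin{itemize}
\item[($*$)] there is an $\omega_1$-strongly compact cardinal, and the measurable cardinals form a set.
\end{itemize}

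\begin{lem} \label{consistency-lemma}
If ZFC is consistent with the existence of a strongly compact cardinal, then it is consistent with~\textup{($*$)}.
\end{lem}

\begin{proof}
Let $\kappa$ be strongly compact. If no inaccessible cardinal lies above $\kappa$, then ($*$) holds. Otherwise, let $\lambda$ be the least such cardinal. Then $V_\lambda$ is a model of ZFC in which $\kappa$ is strongly compact and no inaccessible cardinal lies above~$\kappa$.
\end{proof}

We will call a directed poset $I$ \emph{ultradirected} if there is a countably complete ultrafilter on $I$ containing the set $\{j\mid j\ge i\}$ for every $i\in I$. In such a poset, every countable subset has an upper bound.

Given an infinite cardinal $\mu$ and a set $J$, let $\Pi_\mu(J)$ be the set of all partitions of $J$ into at most $\mu$ nonempty blocks. We write $P\le P'$ if $P'$ refines~$P$. Viewing a partition as the set of its blocks, we obtain an inverse system of sets indexed by $\Pi_\mu(J)$, together with compatible maps $J\to P$.

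\begin{lem} \label{partitions-lemma}
Assume~\textup{($*$)}. Then there is an infinite cardinal $\mu$ such that, for every set $J$, \par
\textup{(a)} the poset\/ $\Pi_\mu(J)$ is ultradirected; \par
\textup{(b)} the map $J\to\varprojlim_{P\in\Pi_\mu(J)}P$ is bijective.
\end{lem}

\begin{proof}
Let $\kappa$ be $\omega_1$-strongly compact. Choose a cardinal $\nu\ge\kappa$ larger than all the measurable cardinals, and put $\mu=2^\nu$.

Part~(a): since $\mu^\nu=\mu$, any $\nu$ elements of $\Pi_\mu(J)$ have a common refinement in $\Pi_\mu(J)$. So the sets $\{P'\mid P'\ge P\}$ generate a $\kappa$-complete proper filter, which is contained in a countably complete ultrafilter.

Part~(b): partitions with two blocks separate the points of $J$, so the map is injective. Let $(B_P\in P)_P$ be an element of the inverse limit. The subsets of $J$ containing some $B_P$ form an ultrafilter $\mathcal W$, which contains one block of every partition of $J$ into at most $\mu$ parts. Thus $\mathcal W$ is $\mu^+$-complete. For a nonprincipal countably complete ultrafilter, the largest cardinal $\lambda$ such that it is $\lambda$-complete is measurable~\cite[Chapter~10]{Jech}. No measurable cardinal exceeds $\mu$, so $\mathcal W$ is principal. The point generating it lies in all the blocks~$B_P$.
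\end{proof}

\Section{A Self-Orthogonal Slender Module} \label{slender-secn}

\subsection{Posing the problem}
Suppose that a module $Y$ has $\Ext^n(Y^J,Y)=0$ for all $J$ and all $n\ge1$. Then the dual construction of approximations is under control, as in~\cite[Section~2.3]{Pos}. The familiar modules with this property, such as the cotilting ones, are pure-injective, so there are very many homomorphisms $Y^J\to Y$.

Can the same vanishing hold when there are no homomorphisms $Y^J\to Y$ except for the linear combinations of the projections? We will reduce this question to one about inverse systems of vector spaces with bases.

\subsection{Inverse systems of vector spaces with bases}
For a pointed set $S$, let $k[S]$ be the vector space spanned by $S$, with the base point identified with zero. Each $x\in k[S]$ has a finite support $\supp x$, consisting of points other than the base point. The inverse limit of a system of pointed sets is again a pointed set; we call its elements \emph{threads}.

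\begin{lem} \label{lim-zero-lemma}
Let $I$ be a poset in which every countable subset has an upper bound, and let $(S_i)_{i\in I}$ be an inverse system of pointed sets. Then the natural map $k[\varprojlim S_i]\to\varprojlim k[S_i]$ is bijective.
\end{lem}

\begin{proof}
Finitely many distinct threads have distinct components at all large enough indices. Applying this to a finite set of threads together with the base thread, we see that the map is injective.

Let $(x_i)\in\varprojlim k[S_i]$. For $j\ge i$, the set $\supp x_i$ is contained in the image of $\supp x_j$. So the number $|\supp x_i|$ is a nondecreasing function of~$i$. It is bounded, since every sequence of indices has an upper bound. Let its maximum be attained at~$i_0$. For $j\ge i\ge i_0$, the transition map then restricts to a bijection $\supp x_j\to\supp x_i$, which preserves the coefficients. These bijections define finitely many threads, and $(x_i)$ is a linear combination of them.
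\end{proof}

No bound on the sizes of the sets $S_i$ is imposed in the next proposition. This is essential: our sets will be larger than all the measurable cardinals.

\begin{prop} \label{vanishing-prop}
Let $I$ be an ultradirected poset and $(S_i)_{i\in I}$ an inverse system of pointed sets. Then\/ $\varprojlim^nk[S_i]=0$ for all $n\ge1$.
\end{prop}

\begin{proof}
Let $\U$ be an ultrafilter on $I$ as in the definition. For a set or a vector space $S$, denote by $S^\U$ its ultrapower, i.~e., the set of functions $I\to S$ modulo agreement on a member of~$\U$. We regard $S$ as a subset of $S^\U$ via the constant functions.

For any pointed set $S$, the natural map $k[S^\U]\to k[S]^\U$ is bijective. Indeed, finitely many distinct points of $S^\U$, other than the base point, are represented by functions whose values are distinct and different from the base point on a member of~$\U$. This proves injectivity. Given a function $x\colon I\to k[S]$, write $x(j)=\sum_{r=1}^{m(j)}c_r(j)s_r(j)$ with $c_r(j)\in k$ and $s_r(j)\in S$. There are only countably many possible lists $(m,c_1,\dots,c_m)$. Since $\U$ is countably complete, one list occurs for all $j$ in a member of~$\U$. This proves surjectivity.

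Let $T_i$ be the pointed set obtained from $S_i^\U$ by collapsing $S_i$ to the base point. We have a short exact sequence of inverse systems
\begin{equation} \label{ultrapower-seq}
 0\rarrow k[S_i]\rarrow k[S_i^\U]\rarrow k[T_i]\rarrow0.
\end{equation}

We claim that the map $\varprojlim^nk[S_i]\to\varprojlim^nk[S_i^\U]$ is zero for $n\ge1$. Let $c$ be an $n$-cocycle with values in $(k[S_i])$. Define $b(i_0,\dots,i_{n-1})\in k[S_{i_0}]^\U$ as the class of the function
\[
 j\longmapsto c(i_0,\dots,i_{n-1},j).
\]
This function is defined on the set $\{j\mid j\ge i_{n-1}\}$, which belongs to~$\U$. The equations $(dc)(i_0,\dots,i_n,j)=0$ for $j\ge i_n$ say that $db=(-1)^nc$. This proves the claim. Consequently, the connecting map
\begin{equation} \label{connecting-map}
 \varprojlim\nolimits^{n-1}k[T_i]\rarrow\varprojlim\nolimits^nk[S_i]
\end{equation}
of the sequence~\eqref{ultrapower-seq} is surjective for every $n\ge1$.

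Next, every thread $(t_i)$ of the system $(T_i)$ lifts to a thread of $(S_i^\U)$. This is clear for the base thread. Otherwise, some $t_{i_0}$ is not the base point, and then neither is $t_j$ for any $j\ge i_0$. These points $t_j$ are elements of $S_j^\U\setminus S_j$, and they are compatible with the transition maps of $(S_j^\U)$. So they determine the desired thread.

By Lemma~\ref{lim-zero-lemma} applied to $(T_i)$, it follows that $\varprojlim k[S_i^\U]\to\varprojlim k[T_i]$ is surjective. Hence the map~\eqref{connecting-map} is zero for $n=1$. As it is also surjective, we have $\varprojlim^1k[S_i]=0$.

This holds for every inverse system of pointed sets over $I$, and $(T_i)$ is such a system. The surjectivity of~\eqref{connecting-map} now gives the assertion for all $n$ by induction.
\end{proof}

\subsection{The full linear ring}
From now on we assume~($*$) and fix a cardinal $\mu$ as in Lemma~\ref{partitions-lemma}. Put
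\[
 Y=k^{(\mu)}\qquad\text{and}\qquad R=\End_k(Y).
\]
So $Y$ is a left $R$-module of cardinality~$\mu$. For any vector space $U$, the space $\Hom_k(U,Y)$ is an $R$-module, and there is the evaluation map
\[
 \mathrm{ev}\colon U\rarrow\Hom_R(\Hom_k(U,Y),Y),
 \qquad\mathrm{ev}_u(w)=w(u).
\]

\begin{thm} \label{slender-thm}
Assume~\textup{($*$)}. The $R$-module $Y$ is projective, and\/ $\End_R(Y)=k$. For every vector space $U$, the map\/ $\mathrm{ev}$ is bijective and
\[
 \Ext_R^n(\Hom_k(U,Y),Y)=0\qquad\text{for all }n\ge1.
\]
In other words, $\Hom_R(Y^J,Y)=k^{(J)}$ and\/ $\Ext_R^n(Y^J,Y)=0$ for all sets $J$ and all $n\ge1$.
\end{thm}

\begin{proof}
For $U=Y$, we have $\Hom_k(U,Y)=R$, and $\mathrm{ev}$ is bijective. Any space $U$ of dimension at most $\mu$ is a direct summand of~$Y$. For such $U$, therefore, the module $\Hom_k(U,Y)$ is projective and $\mathrm{ev}$ is bijective. Taking $U=k$ gives the first assertion.

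Let $U=k^{(J)}$ be arbitrary, so that $\Hom_k(U,Y)=Y^J$. For $P\in\Pi_\mu(J)$, the functions $J\to Y$ that are constant on the blocks of $P$ form a submodule $Y^P=\Hom_k(k^{(P)},Y)$. Since $Y$ has cardinality $\mu$, the module $Y^J$ is the directed union of these submodules. By the previous paragraph, $Y^P$ is projective and $\Hom_R(Y^P,Y)=k^{(P)}$, naturally in~$P$. Lemma~\ref{ext-lim-lemma} gives
\[
 \Ext^n_R(Y^J,Y)\simeq\varprojlim\nolimits^n_{P\in\Pi_\mu(J)}k^{(P)}.
\]
Adjoin a base point to each set~$P$. For $n\ge1$, the right-hand side vanishes by Lemma~\ref{partitions-lemma}(a) and Proposition~\ref{vanishing-prop}. For $n=0$, the map $\mathrm{ev}$ is identified with the natural map $k^{(J)}\to\varprojlim k^{(P)}$. The latter is bijective by Lemmas~\ref{partitions-lemma} and~\ref{lim-zero-lemma}.
\end{proof}

The following corollary is not needed below, but it explains the construction of the next section.

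\begin{cor} \label{double-dual-cor}
Assume~\textup{($*$)}. Every object $X\in\sD(R)$ has a $Y$-localization. Its local term is $Z=\prod_{n\in\Z}\Hom_k(U_n,Y)[n]$, where $U_n=\Hom_{\sD(R)}(X,Y[n])$.
\end{cor}

\begin{proof}
Choosing bases in the spaces $U_n$, we identify $Z$ with a product of shifts of~$Y$. So $Z$ is $Y$-local, and the basis vectors define a morphism $X\to Z$. Being a complex with zero differential, $Z$ is also the direct sum of the complexes $\Hom_k(U_n,Y)[n]$. By Theorem~\ref{slender-thm}, we have $\Hom_{\sD(R)}(Z,Y[m])=U_m$, and the morphism $X\to Z$ induces the identity map of~$U_m$. Thus its cone is $Y$-acyclic.
\end{proof}

In particular, the $Y$-localization of $Y\ot_kV$ is $\Hom_k(V^*,Y)$. On the spaces $\Hom_R(Y,{-})$, it induces the embedding $V\to V^{**}$.

\Section{A Cohomology Theory without a Localization} \label{main-secn}

\subsection{Posing the problem}
The localization of Corollary~\ref{double-dual-cor} increases the size of arbitrarily large objects. To turn this into a contradiction, we need its output to be fed back into its input.

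Consider two morphisms $\alpha$, $\beta\colon Y\ot_kV\to W$, and suppose that $\alpha$ induces an isomorphism on $\Ext_R^*({-},Y)$. Then $\beta$ defines a linear operator on $V^*$, or equivalently, a map $V\to V^{**}$. The condition on $\alpha$ will be the acyclicity with respect to one module over a larger ring. So the question is whether there can be a universal operator on a dual space.

\subsection{Operators on dual spaces}
By a \emph{triple} $(V,T,\varepsilon)$ we mean a $k$-vector space $V$, an arbitrary linear operator $T\colon V^*\to V^*$, and a vector $\varepsilon\in V^*$. A \emph{morphism of triples} $(V,T,\varepsilon)\to(V',T',\varepsilon')$ is a linear map $f\colon V\to V'$ such that $f^*T'=Tf^*$ and $f^*\varepsilon'=\varepsilon$.

Triples are the same as coalgebras for the functor $V\mapsto k\oplus V^{**}$. The next proposition is an instance of Lambek's lemma~\cite{Lam}.

\begin{prop} \label{lambek-prop}
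No triple receives a morphism from every triple.
\end{prop}

\begin{proof}
Suppose that $(V,T,\varepsilon)$ does. Call a subspace $N\subset V$ \emph{null} if its annihilator $N^\perp\subset V^*$ contains $\varepsilon$ and is preserved by~$T$. Any sum of null subspaces is null, so there is a largest null subspace~$N$. The space $V/N$, whose dual is $N^\perp$, inherits the structure of a triple, and $V\to V/N$ is a morphism. The preimage of a null subspace of $V/N$ is null. Replacing $V$ by $V/N$, we may thus assume that $V$ has no nonzero null subspaces.

If $f$ and $g$ are two morphisms from some triple to $V$, then the image of $f-g$ has the annihilator $\ker(f^*-g^*)$. This annihilator contains $\varepsilon$ and is preserved by~$T$. Hence the image is null, and $f=g$.

Put $V_+=k\oplus V^{**}$, and define $i\colon V\to V_+$ by $i(v)=(\varepsilon(v),\gamma(v))$, where $\gamma(v)(\lambda)=(T\lambda)(v)$ for $\lambda\in V^*$. Make $V_+$ a triple by the rules
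\[
 \varepsilon_+(s,\phi)=s,\qquad
 (T_+\xi)(s,\phi)=\phi(i^*\xi)\quad\text{for }\xi\in V_+^*.
\]
Then $i^*\varepsilon_+=\varepsilon$ and $(i^*T_+\xi)(v)=\gamma(v)(i^*\xi)=(Ti^*\xi)(v)$. So $i$ is a morphism of triples.

By assumption, there is a morphism $f\colon V_+\to V$. By the uniqueness just proved, $fi=\id_V$. For $x=(s,\phi)\in V_+$ and $\lambda\in V^*$, we have $\varepsilon(fx)=\varepsilon_+(x)=s$ and
\[
 \gamma(fx)(\lambda)=(f^*T\lambda)(x)=(T_+f^*\lambda)(x)
 =\phi(i^*f^*\lambda)=\phi(\lambda).
\]
Therefore $if$ is the identity map too, and $V\simeq k\oplus V^{**}$. This is impossible: the right-hand side has larger dimension, whether $\dim V$ is finite or infinite.
\end{proof}

\subsection{The triangular matrix ring}
With $R$ and $Y$ as in Theorem~\ref{slender-thm}, put
\[
 A=\begin{pmatrix} R & Y\oplus Y\\ 0 & k\end{pmatrix}.
\]
An $A$-module is a quadruple $X=(V,W,\alpha,\beta)$, where $V$ is a vector space, $W$ is an $R$-module, and $\alpha$, $\beta\colon Y\ot_kV\to W$ are $R$-linear maps. The functors $X\mapsto V_X=V$ and $X\mapsto W_X=W$ are exact, and we use the same notation for complexes.

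Consider the two $A$-modules
\[
 G=(k,0,0,0)\qquad\text{and}\qquad D=(k^2,Y,\alpha_D,\beta_D),
\]
where $\alpha_D(y\ot(s,t))=sy$ and $\beta_D(y\ot(s,t))=ty$. The two coordinate projections $k^2\to k$ define surjective $A$-module morphisms $a$, $b\colon D\to G$. We define $E$ by the short exact sequence
\begin{equation} \label{E-seq}
 0\rarrow E\rarrow D\overset{a}\rarrow G\rarrow0.
\end{equation}

\begin{lem} \label{adjunction-lemma}
For $X\in\sD(A)$ and $n\in\Z$, there are natural isomorphisms
\[
 \Hom_{\sD(A)}(X,G[n])\simeq H^{-n}(V_X)^*,\qquad
 \Hom_{\sD(A)}(X,D[n])\simeq\Hom_{\sD(R)}(W_X,Y[n]).
\]
Let $X=(V,W,\alpha,\beta)$ be a module, and let $h\colon X\to D$ correspond to $f\colon W\to Y$. Then the functionals $ah$, $bh\in V^*$ are determined by
\[
 f\alpha(y\ot v)=(ah)(v)\,y,\qquad f\beta(y\ot v)=(bh)(v)\,y.
\]
\end{lem}

\begin{proof}
The functor $X\mapsto V_X$ has the right adjoint $V\mapsto(V,0,0,0)$. The functor $X\mapsto W_X$ has the right adjoint taking $N$ to the module $(\Hom_R(Y,N)^2,N,\alpha,\beta)$, where $\alpha$ and $\beta$ evaluate the first and the second component. The latter adjoint takes $Y$ to $D$, because $\End_R(Y)=k$, and it is exact, because $Y$ is projective. All four functors being exact, the adjunctions pass to the derived categories. The displayed formulas express the fact that $h$ commutes with $\alpha$ and~$\beta$.
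\end{proof}

By~\eqref{E-seq}, an object $X\in\sD(A)$ is $E$-acyclic if and only if the maps
\[
 a_*\colon\Hom_{\sD(A)}(X,D[n])\rarrow\Hom_{\sD(A)}(X,G[n])
\]
are bijective for all~$n$. For such $X$, we obtain the linear operator
\[
 T_X=b_*\circ a_*^{-1}\quad\text{on the space}\quad
 \Hom_{\sD(A)}(X,G)=H^0(V_X)^*.
\]
Thus a morphism $p\colon X\to G$ in $\sD(A)$ with $E$-acyclic source defines a triple
\[
 \tau(X,p)=(H^0(V_X),T_X,p).
\]
Let $q\colon X'\to X$ be a morphism of $E$-acyclic objects in $\sD(A)$. Precomposition with $q$ commutes with $a_*$ and~$b_*$. Hence $H^0(V_q)$ is a morphism of triples $\tau(X',pq)\to\tau(X,p)$.

\begin{lem} \label{realization-lemma}
Every triple has the form $\tau(X,p)$, where $X$ is an $E$-acyclic $A$-module and $p\colon X\to G$ is an $A$-module morphism.
\end{lem}

\begin{proof}
Given $(V,T,\varepsilon)$, let $X=(V,W,\alpha,\beta)$, where $W=\Hom_k(V^*,Y)$ and
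\[
 \alpha(y\ot v)(\lambda)=\lambda(v)\,y,\qquad
 \beta(y\ot v)(\lambda)=(T\lambda)(v)\,y
\]
for $\lambda\in V^*$. Let $p\colon X\to G$ be the morphism given by~$\varepsilon$.

By Lemma~\ref{adjunction-lemma} and Theorem~\ref{slender-thm}, the groups $\Hom_{\sD(A)}(X,G[n])$ and $\Hom_{\sD(A)}(X,D[n])$ vanish for $n\ne0$. Furthermore, every $R$-linear map $W\to Y$ has the form $\mathrm{ev}_\lambda$ for a unique $\lambda\in V^*$. If $h\colon X\to D$ corresponds to $\mathrm{ev}_\lambda$, then $ah=\lambda$ and $bh=T\lambda$ by the formulas of Lemma~\ref{adjunction-lemma}. So $a_*$ is bijective in every degree, $X$ is $E$-acyclic, and $T_X=T$.
\end{proof}

\subsection{The main theorem}

\begin{prop} \label{no-precover-prop}
Let $p\colon C\to G$ be a morphism in\/ $\sD(A)$ with $E$-acyclic source. Then there are an $E$-acyclic $A$-module $X$ and an $A$-module morphism $X\to G$ that does not factor through $p$ in\/ $\sD(A)$.
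\end{prop}

\begin{proof}
By Proposition~\ref{lambek-prop}, some triple admits no morphism to $\tau(C,p)$. By Lemma~\ref{realization-lemma}, this triple has the form $\tau(X,p')$ for an $E$-acyclic module $X$ and a module morphism $p'\colon X\to G$. A factorization $p'=pq$ in $\sD(A)$ would induce a morphism $\tau(X,p')\to\tau(C,p)$.
\end{proof}

\begin{thm} \label{main-thm}
Assume that there is an $\omega_1$-strongly compact cardinal and that the measurable cardinals form a set. Then there are a ring $A$, an $A$-module $E$, and a simple $A$-module $G$ such that $G$ has no ${}^\perp E$-precover in\/ $\sD(A)$. In particular, $G$ has no $E$-localization, and there is no Bousfield localization functor on\/ $\sD(A)$ with kernel ${}^\perp E$.
\end{thm}

\begin{proof}
Take $A$, $E$, and $G$ as above. The first assertion is Proposition~\ref{no-precover-prop}, and the others follow by Lemma~\ref{precover-lemma}.
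\end{proof}

\begin{cor} \label{independence-cor}
Consider the following assertion: for every ring $A$ and every $E\in\sD(A)$, each object of\/ $\sD(A)$ has an $E$-localization. \par
\textup{(a)} If ZFC is consistent with the existence of a strongly compact cardinal, then the assertion is not provable in ZFC. \par
\textup{(b)} If ZFC is consistent with Vop\v enka's principle, then the assertion is independent of ZFC.
\end{cor}

\begin{proof}
Part~(a) follows from Lemma~\ref{consistency-lemma} and Theorem~\ref{main-thm}.

Part~(b): Vop\v enka's principle implies the existence of a strongly compact cardinal~\cite[Chapter~20]{Jech}, so part~(a) applies. On the other hand, it is proved in~\cite{CGR} that, under Vop\v enka's principle, every localizing subcategory of the homotopy category of a stable combinatorial model category is coreflective. This applies to ${}^\perp E\subset\sD(A)$. The cone of the coreflection of any object is $E$-local, so the assertion holds under Vop\v enka's principle.
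\end{proof}

\begin{rem}
The two halves of~($*$) do different jobs. The compact cardinal makes the higher $\Ext$ groups in Theorem~\ref{slender-thm} vanish, while the bound on measurable cardinals keeps the $\Hom$ groups small. By Corollary~\ref{independence-cor}(b), some set-theoretic hypothesis is unavoidable in Theorem~\ref{main-thm}, unless Vop\v enka's principle is inconsistent. The theorem can also be read as a lower bound: if one strongly compact cardinal exists, then the existence of cohomological localizations over all rings implies that there is a proper class of measurable cardinals.
\end{rem}

\Section{Illustration: Cotorsion Pairs and Verdier Quotients} \label{illustration-secn}

In this section we assume~($*$) and keep the notation $A$, $E$, and $G$ of Section~\ref{main-secn}.

\subsection{Cotorsion pairs of complexes}
The abelian category $\sC(A)$ is the category of graded modules over the ring $A[\delta]/(\delta^2)$. We use the terminology of~\cite[Section~1]{Pos} for cotorsion pairs in it. Choose an injective coresolution $Q^\bullet$ of the module $E$, and put $Q=\prod_{n\in\Z}Q^\bullet[n]$.

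\begin{cor} \label{cotorsion-cor}
The cotorsion pair in\/ $\sC(A)$ cogenerated by the complex $Q$ is hereditary, and its left class $\F$ consists of all the $E$-acyclic complexes. The complex $G$ has no $\F$-precover, so this cotorsion pair is not complete.
\end{cor}

\begin{proof}
The terms of $Q$ are injective, and $Q^\bullet$ is a bounded below complex of injective modules. Hence, for any complex $X$,
\[
 \Ext^1_{\sC(A)}(X,Q)\simeq\Hom_{\Hot(A)}(X,Q[1])\simeq
 \prod\nolimits_{n\in\Z}\Hom_{\sD(A)}(X,E[n]).
\]
This identifies~$\F$. The class $\F$ is closed under the kernels of epimorphisms, so the cotorsion pair is hereditary. An $\F$-precover of $G$ in $\sC(A)$ would contradict Proposition~\ref{no-precover-prop}. In a complete cotorsion pair, every object has a precover by the left class.
\end{proof}

Unlike the class of Whitehead groups in~\cite{ES}, the class $\F$ is closed under direct limits and has the two-out-of-three property for short exact sequences. So these closure properties do not rescue the dual of the Eklof--Trlifaj theorem. Proposition~\ref{no-precover-prop} also shows that $G$ has no precover in the module category by the class $\{X\mid\Ext_A^n(X,E)=0\text{ for all }n\ge0\}$.

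\subsection{Reflections, quotients, and model structures}

\begin{cor} \label{quotient-cor}
\textup{(a)} Let $\mathcal L\subset\sD(A)$ be the smallest full triangulated subcategory containing $E$ and closed under products. Then the inclusion $\mathcal L\to\sD(A)$ has no left adjoint. \par
\textup{(b)} In the Verdier quotient\/ $\sD(A)/{}^\perp E$, the morphisms between some pair of objects form a proper class. \par
\textup{(c)} There is no model structure on\/ $\sC(A)$ whose weak equivalences are the morphisms with $E$-acyclic cones.
\end{cor}

\begin{proof}
Part~(a): let $G\to Z$ be a reflection of $G$ in~$\mathcal L$. The object $Z$ is $E$-local, like all the objects of~$\mathcal L$. The morphism $G\to Z$ induces bijections on $\Hom_{\sD(A)}({-},E[n])$ for all $n$, so its cone is $E$-acyclic. This is an $E$-localization of $G$, contrary to Theorem~\ref{main-thm}.

Part~(b): the Verdier quotient functor by a localizing subcategory preserves direct sums. If the quotient category had Hom sets, then Brown representability in $\sD(A)$ would provide a right adjoint to this functor~\cite[Example~8.4.5]{Nee}. This would give a Bousfield localization functor with kernel ${}^\perp E$, contrary to Theorem~\ref{main-thm}.

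Part~(c): the homotopy category of such a model structure would be equivalent to $\sD(A)/{}^\perp E$. But the homotopy category of a model category has Hom sets, contrary to part~(b).
\end{proof}

\end{document}
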